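\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\eps}{\epsilon}
\newcommand{\Tmix}{T_{\mathrm{mix}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbf{Pr}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Sup}{\mathcal{S}}
\newcommand{\Cand}{\mathcal{C}}
\newcommand{\Clu}{\mathcal{K}}
\newcommand{\Adj}{\mathsf{N}}
\newcommand{\one}{\mathbf{1}}

\title{Cutoff for the Glauber Dynamics in the Tree Uniqueness Region}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On $n$-vertex graphs of maximum degree $\Delta$, the Glauber dynamics for the hard-core model mixes in $O(n\log n)$ steps when the fugacity $\lambda$ is below the tree uniqueness threshold $\lambda_c(\Delta)$. We show that for a wide class of graphs it mixes abruptly. Suppose that $\lambda\le(1-\delta)\lambda_c(\Delta)$, that $\Delta\ge\Delta_0(\delta)$, and that every vertex lies on at most $\eta(\delta)\Delta^3$ four-cycles. Then the distance to equilibrium falls from near $1$ to near $0$ within $O(n\log\Delta+n\log\log n)$ steps, so there is cutoff whenever $\Delta=n^{o(1)}$. This covers all graphs of girth at least five, and random regular bipartite graphs, for which the threshold is sharp.

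The proof rests on a general criterion: cutoff holds as soon as each single initial spin is unlikely to be needed to compute a much later configuration. The criterion requires no monotonicity, curvature or bound on the growth of the graph. We verify it for the hard-core model by running belief propagation (BP) along chains of disagreements. It also gives cutoff for the Ising model on every graph of bounded degree, with arbitrary signs and external fields, throughout Dobrushin's regime $\Delta\tanh|\beta|<1$.
\end{abstract}

\section{Introduction}

\subsection*{Background}

Let $G=(V,E)$ be a graph with $n$ vertices and maximum degree $\Delta$. The hard-core model with fugacity $\lambda>0$ is the distribution $\mu$ on the independent sets of $G$ with $\mu(\sigma)\propto\lambda^{|\sigma|}$. Its complexity changes at
\[
\lambda_c(\Delta)=\frac{(\Delta-1)^{\Delta-1}}{(\Delta-2)^\Delta}\sim\frac{e}{\Delta},
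\]
the uniqueness threshold of the infinite $\Delta$-regular tree. Below this value the partition function can be approximated efficiently \cite{Weitz}, now even deterministically for unbounded degree \cite{YZ}. Above it, approximation is impossible unless $\mathsf{NP}=\mathsf{RP}$ \cite{Sly,SlySun}.

Efthymiou, Hayes, \v{S}tefankovi\v{c}, Vigoda and Yin \cite{EHSVY} showed that the Glauber dynamics reaches this threshold. They proved $O(n\log n)$ mixing for $\lambda<(1-\delta)\lambda_c(\Delta)$ on graphs of large degree and girth at least seven, by relating the dynamics to loopy BP. Spectral independence later removed both restrictions \cite{ALO,CLV,CE,CFYZ}. At $\lambda_c$ the mixing time is polynomial but can be $\Omega(n^{4/3})$ \cite{CCYZ}. Beyond $\lambda_c$ it is exponential on random regular bipartite graphs \cite{MWW}.

With the order of the mixing time settled, the next question is whether the chain has \emph{cutoff}, that is, whether the mixing time is asymptotically independent of the required accuracy. Peres conjectured that rapidly mixing Glauber dynamics behave this way (see \cite{LP}). Lubetzky and Sly proved cutoff for the Ising model on lattices \cite{LS13}. They extended it to graphs of subexponential growth, for monotone systems under strong spatial mixing and for general systems at high enough temperature \cite{LS14}. On arbitrary graphs they treated the ferromagnetic Ising model at inverse temperature $\beta<\kappa/\Delta$, for a small constant $\kappa$ \cite{LS17}. The curvature method of Salez \cite{Salez} and Pedrotti and Salez \cite{PS} also applies to arbitrary graphs of bounded degree. For the hard-core model it needs $\lambda$ to be at most about $1/\Delta$. To our knowledge, no previous result gives cutoff up to the uniqueness threshold on the graphs that witness this threshold, such as random regular bipartite graphs.

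\subsection*{Main Results}

One step of the Glauber dynamics picks a uniformly random vertex and resamples its spin from $\mu$, conditional on all the other spins. Let $\Tmix(\eps)$ be the least number of steps after which the total variation distance to $\mu$ is at most $\eps$, from every initial state. A sequence of chains has cutoff if $\Tmix(\eps)/\Tmix(1-\eps)\to1$ for every fixed $\eps\in(0,1/2)$.

\begin{theorem}\label{thm:main}
For every $\delta\in(0,1)$ there are $\eta>0$, $\Delta_0$ and $C$ with the following property. Let $G$ have maximum degree $\Delta\ge\Delta_0$, and suppose that every vertex lies on at most $\eta\Delta^3$ cycles of length four. Let $0<\lambda\le(1-\delta)\lambda_c(\Delta)$. Then for all $\eps\in(0,1/2)$, the hard-core Glauber dynamics satisfies $\Tmix(\eps)\le Cn\log(n/\eps)$ and
\[
\Tmix(\eps)-\Tmix(1-\eps)\le Cn\log\Big(\frac{\Delta\log n}{\eps}\Big).
\]
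If moreover $\Delta\le n^{1/4}$ and $n\ge C$, then $\Tmix(1/4)\ge\frac1{20}n\log n$. In particular, there is cutoff along every sequence of such instances with $n\to\infty$ and $\Delta=n^{o(1)}$.
\end{theorem}

The new statement is the bound on the window. The $O(n\log n)$ bound is known, and is included because the proof gives it directly.

In any graph a vertex lies on at most $\Delta^3$ four-cycles, so the hypothesis only excludes a constant fraction of the maximum. It is much weaker than the girth condition of \cite{EHSVY}. It permits triangles, and it holds for hypercubes and high-dimensional tori. It also holds for random regular graphs.

\begin{theorem}\label{thm:random}
For every $\delta\in(0,1)$ there is $\Delta_0$ such that the following holds for each fixed $\Delta\ge\Delta_0$ and $0<\lambda\le(1-\delta)\lambda_c(\Delta)$. With probability $1-o(1)$, the Glauber dynamics on a uniformly random $\Delta$-regular graph, or $\Delta$-regular bipartite graph, has cutoff with window $O(n\log\log n)$.
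\end{theorem}

For the Ising model we need no assumption on short cycles.

\begin{theorem}\label{thm:ising}
For all $\delta\in(0,1)$ and $\Delta$ there is $C$ with the following property. Let $G$ have maximum degree at most $\Delta$, and let
\[
\mu(\sigma)\propto\exp\Big(\sum_{uv\in E}\beta_{uv}\sigma_u\sigma_v+\sum_v h_v\sigma_v\Big),\qquad\sigma\in\{-1,+1\}^V,
\]
with arbitrary real $\beta_{uv}$ and $h_v$. If $\sum_{v:\,uv\in E}\tanh|\beta_{uv}|\le1-\delta$ for every $u$, then for all $\eps\in(0,1/2)$,
\[
\Tmix(\eps)-\Tmix(1-\eps)\le Cn\log\Big(\frac{\log(en)}{\eps}\Big).
\]
In particular, there is cutoff as $n\to\infty$.
\end{theorem}

For uniform couplings this covers $\Delta\tanh|\beta|<1$, while the tree threshold is $(\Delta-1)\tanh|\beta|=1$. So the range is asymptotically optimal as $\Delta\to\infty$.

\subsection*{Contributions}

The main idea is a short route from coupling to cutoff. Suppose that a set $B$ distinguishes the chain at time $t$ from equilibrium. Consider the conditional probability of ending in $B$, given the state at a slightly earlier time. If this quantity is concentrated, then it distinguishes the earlier state from equilibrium almost perfectly, and cutoff follows. Arguments of this kind underlie the curvature method \cite{Salez,PS}, in which curvature supplies the concentration.

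We get the concentration from the \emph{update support} of Lubetzky and Sly \cite{LS13}, the random set of initial spins on which a later configuration depends. Their proofs need detailed information about the geometry of such sets. We use only the probability that the support contains one given vertex. The tool is an inequality from the theory of noise sensitivity \cite{BKS,SS,GP}: a random set of independent bits reveals little about any fixed function of the bits, provided each bit is unlikely to be included. The bits we apply it to are created by doubling the clocks of the dynamics and then thinning them.

For the hard-core model, a vertex is in the support only if it starts a long chain of potential disagreements. We follow one chain forward in time and run a BP computation of bounded depth at each of its steps. As in bounding chains \cite{HN,Huber}, the computation tries to certify that the step is blocked for all initial states at once. Most of these computations are independent, and the weight function of \cite{EHSVY} then makes the chains subcritical up to $\lambda_c$.

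\subsection*{Outline of Paper}

Section~\ref{sec:BP} records the facts we need about BP. Section~\ref{sec:criterion} proves the cutoff criterion, and Section~\ref{sec:uniformity} verifies it for the hard-core model. Section~\ref{sec:proofs} proves Theorems~\ref{thm:main}--\ref{thm:ising}. The passage to discrete time and the lower bound in Theorem~\ref{thm:main} are in the appendix.

\section{BP Convergence}\label{sec:BP}

Write $N[v]$ for the closed neighborhood of $v$, and put
\[
D=\Delta+1,\qquad c=\lambda D,\qquad\rho=\sqrt{1-\delta/2}.
\]
Since $D\lambda_c(\Delta)\to e$, we may take $\Delta_0$ so large that $c\le\rho^2e<3$ and $\lambda\le1/2$. We use the following large-degree form of the BP operator on $[0,1]^V$:
\[
F(\omega)(v)=\exp\Big(-\lambda\sum_{u\in N[v]}\omega(u)\Big).
\]
The next lemma is the analogue for $F$ of the results in Sections 2 and 3 of \cite{EHSVY}.

\begin{lemma}\label{lem:BP}
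The map $F$ has a unique fixed point $\omega^*$, and $\|F^J(\one)-\omega^*\|_\infty\le2\rho^J$ for all $J\ge0$. The function $\Phi=1/\sqrt{\omega^*}$ satisfies $1\le\Phi\le5$ and
\begin{equation}\label{eq:Phi}
\lambda\sum_{u\in N[v]}\omega^*(u)\Phi(u)\le\rho\,\Phi(v)\qquad\text{for all }v\in V.
\end{equation}
\end{lemma}

\begin{proof}
In the coordinates $y=\sqrt\omega$, the $v$-th coordinate of the map is $e^{-a/2}$, where $a=\lambda\sum_{u\in N[v]}y_u^2$. By Cauchy--Schwarz, the absolute values of its partial derivatives sum to
\[
e^{-a/2}\,\lambda\sum_{u\in N[v]}y_u\le\sqrt{c\,a\,e^{-a}}\le\sqrt{c/e}\le\rho.
\]
So the map is a $\rho$-contraction of $[0,1]^V$ in the maximum norm, which gives the first two claims. At the fixed point $e^{-a/2}=1/\Phi(v)$, and the display becomes \eqref{eq:Phi}. Finally $\Phi\le e^{c/2}<5$.
\end{proof}

\section{Sparse Supports Imply Cutoff}\label{sec:criterion}

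Consider a continuous-time chain $(X_t)$ on a finite set $\Omega$ of spin configurations of a graph with $n$ vertices and maximum degree at most $\Delta$. It is driven by independent Poisson processes of \emph{marks}, one process for each vertex. A mark at $v$ specifies a map from $\Omega$ to $\Omega$ that changes only the spin of $v$. A mark is \emph{blind} if the new spin is a function of the old spin of $v$. Otherwise it is \emph{looking}, and the new spin is a function of the spins in $N[v]$. We assume that looking marks arrive at rate at most $b/\Delta$ at each vertex.

Let $P_t$ be the semigroup and $\mu$ a stationary distribution. Put $d(t)=\max_x\|P_t(x,\cdot)-\mu\|_{\mathrm{TV}}$.

We say that the chain has \emph{$(A,\gamma)$-sparse supports}, where $A\ge1$ and $0<\gamma\le1$, if for every $\tau\ge0$ there are a random map $\varphi:\Omega\to\Omega$ and a random set $\Sup\subseteq V$, defined jointly, such that:
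\begin{enumerate}
\item $\varphi(y)$ has law $P_\tau(y,\cdot)$ for each $y$;
\item $\varphi(y)=\varphi(y')$ whenever $y$ and $y'$ agree on $\Sup$;
\item $\Prob[v\in\Sup]\le Ae^{-\gamma\tau}$ for each $v$.
\end{enumerate}
The map $\varphi$ need not be built from the marks. It is constant when $\Sup$ is empty, so
\begin{equation}\label{eq:mix}
d(t)\le nAe^{-\gamma t}.
\end{equation}

\begin{theorem}\label{thm:criterion}
Suppose that the chain has $(A,\gamma)$-sparse supports. For $\eps\in(0,1/2)$ put
\[
s(\eps)=\frac1\gamma\log\frac{20Ae^{2b}\log(en)}{(1-e^{-\gamma})\,\eps^3}.
\]
If $t\ge s(\eps)$ and $d(t)>\eps$, then $d(t-s(\eps))>1-\eps$.
\end{theorem}

The proof is based on the next lemma. It says that the noise in one unit of time has little effect on the probability of any much later event.

\begin{lemma}\label{lem:window}
Let $y\in\Omega$, $u\in[0,1]$, $\tau\ge0$ and $h:\Omega\to[0,1]$. If $Y$ has law $P_u(y,\cdot)$, then
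\[
\Var\big(P_\tau h(Y)\big)\le2Ae^{2b}\log(en)\,e^{-\gamma\tau}.
\]
\end{lemma}

\begin{proof}
Let $\xi$ be the set of marks in $[0,u]$. Write $Y=Y(\xi)$ and $\Psi(\xi)=P_\tau h(Y(\xi))$. Let $\xi'$ be an independent copy of $\xi$, and let $\Cand=\xi\cup\xi'$. By symmetry,
\[
2\,\E[\Psi(\xi)\mid\Cand]=\E[\Psi(\xi)+\Psi(\xi')\mid\Cand].
\]
Taking variances gives $\Var(\E[\Psi\mid\Cand])\le\frac12\Var(\Psi)$, as in \cite{DKS}. Hence
\begin{equation}\label{eq:half}
\Var(\Psi)\le2\,\E\,\Var(\Psi\mid\Cand).
\end{equation}

Now fix $\Cand$. Each of its points belongs to $\xi$ according to an independent fair coin. Let $z_v$ be the collection of coins at the vertex $v$. Let $\Clu(v)$ be the set of endpoints of paths $v=w_0,w_1,\dots,w_k$, with $k\ge0$, such that $\Cand$ has looking marks at $w_1,\dots,w_k$ at increasing times. The spin of $w$ in $Y$ depends only on those $z_v$ for which $w\in\Clu(v)$.

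Take an independent pair $(\varphi,\Sup)$ for time $\tau$, and put $H=h(\varphi(Y))$. For fixed $(\varphi,\Sup)$, the function $H$ of the coins depends only on the $z_v$ with $v$ in
\[
\Sup'=\{v:\Clu(v)\cap\Sup\ne\emptyset\}.
\]
Let $H=\sum_{T\subseteq V}H_T$ be its orthogonal (Hoeffding) decomposition with respect to the independent variables $z_v$. Then $H_T=0$ unless $T\subseteq\Sup'$. Since $\Psi$ is the average of $H$ over $(\varphi,\Sup)$, Cauchy--Schwarz gives, for $T\neq\emptyset$,
\[
\|\Psi_T\|_2^2=\big\|\E_{\varphi,\Sup}[\one\{T\subseteq\Sup'\}H_T]\big\|_2^2
\le\max_v\Prob[v\in\Sup']\cdot\E_{\varphi,\Sup}\|H_T\|_2^2 .
\]
Sum over $T\ne\emptyset$, and use that $H$ has variance at most $1/4$. This yields
\[
\Var(\Psi\mid\Cand)\le\tfrac14Ae^{-\gamma\tau}\max_v|\Clu(v)|.
\]

Finally we average over $\Cand$. As time runs, $\Clu(v)$ gains a vertex at rate at most $2b|\Clu(v)|$. Its size is therefore dominated by a Yule process at time $1$, so $\Prob[|\Clu(v)|>m]\le(1-e^{-2b})^m$. A union bound gives $\E\max_v|\Clu(v)|\le3e^{2b}\log(en)$. The lemma follows from \eqref{eq:half}.
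\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Write $s=s(\eps)$. Choose $x$ and $B\subseteq\Omega$ with $P_t(x,B)>\mu(B)+\eps$, and put $f=P_s\one_B$.

For any $r\ge0$, consider the martingale $(P_{r-u}f(X_u))_{0\le u\le r}$ with $X_0=x$. Cut $[0,r]$ at the times $r-1,r-2,\dots$. By Lemma~\ref{lem:window} with $\tau=s+j$, the increment over the piece ending at $r-j$ has conditional variance at most $2Ae^{2b}\log(en)e^{-\gamma(s+j)}$. Summing over $j\ge0$,
\[
\Var\big(f(X_r)\big)\le\eps^3/10.
\]
Letting $r\to\infty$ and using \eqref{eq:mix}, the same bound holds for $\Var_\mu(f)$.

The mean of $f$ is $\mu(B)$ under $\mu$, and exceeds $\mu(B)+\eps$ under $P_{t-s}(x,\cdot)$. By Chebyshev's inequality, the set $\{f>\mu(B)+\eps/2\}$ has probability at most $0.4\,\eps$ under the first law and at least $1-0.4\,\eps$ under the second.
\end{proof}

The following discrete-time version is proved in Appendix~\ref{app:discrete}.

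\begin{proposition}\label{prop:discrete}
In the setting of Theorem~\ref{thm:criterion}, suppose that the generator is $\nu(P-I)$, where $n\le\nu\le2n$ and $P$ is an irreducible, reversible transition matrix with nonnegative eigenvalues. There is $C=C(b,\gamma)$ such that, for all $\eps\in(0,1/2)$, the discrete chain $P$ satisfies
\[
\Tmix(\eps)\le Cn\log(nA/\eps),\qquad\Tmix(\eps)-\Tmix(1-\eps)\le Cn\log\Big(\frac{A\log(en)}\eps\Big).
\]
\end{proposition}

The transition matrix of a Glauber dynamics is an average of orthogonal projections in $L^2(\mu)$, so its eigenvalues are nonnegative.

\section{Local Uniformity along Chains of Disagreements}\label{sec:uniformity}

We run the hard-core dynamics in continuous time. An occupied vertex is vacated at rate $1$, and a vertex $v$ with $N[v]$ empty becomes occupied at rate $\lambda$. The generator is $n(1+\lambda)(P-I)$, where $P$ is the discrete Glauber dynamics. Deaths are blind marks and attempted births are looking marks, so we may take $b=3$.

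\begin{theorem}\label{thm:support}
For every $\delta\in(0,1)$ there are $\eta,\Delta_0,C$ and $\gamma>0$ such that, under the hypotheses of Theorem~\ref{thm:main}, this chain has $(C\Delta^{15},\gamma)$-sparse supports.
\end{theorem}

The hypothesis on four-cycles enters only through a bound on numbers of walks. Let $\Adj$ be the adjacency matrix of $G$ plus the identity, and put $\theta=(2\eta+6/D)^{1/2}$. Then
\begin{equation}\label{eq:walks}
\Adj^m(v,w)\le\theta D^{m-1}\qquad\text{for all }v,w\in V\text{ and }m\ge3.
\end{equation}
Indeed, a closed walk counted by $\Adj^4(w,w)$ either goes round a four-cycle, or has two equal vertices among its first four. So $\Adj^4(w,w)\le2\eta\Delta^3+6D^2$. By Cauchy--Schwarz,
\[
\Adj^3(v,w)=\sum_{u\in N[v]}\Adj^2(u,w)\le\big(D\,\Adj^4(w,w)\big)^{1/2}\le\theta D^2 .
\]
The case $m>3$ follows by induction. We can make $\theta$ as small as we like through the choice of $\eta$ and $\Delta_0$.

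\subsection{Rods and chains}

We build $\varphi$ from the loss network representation of the dynamics (see \cite{FFG}). A \emph{rod} has a site $v$, a birth time $s$ and a lifetime $\ell$, and is alive during $[s,s+\ell)$. Each vertex has an \emph{initial rod}, born at time $0$, with an independent $\mathrm{Exp}(1)$ lifetime. The other rods form an independent Poisson process $\Pi$, with intensity $\lambda\,ds\,e^{-\ell}d\ell$ at each site, for $s>0$.

Let $B(w,t)$ be the region consisting of all possible rods that have their site in $N[w]$, are born before $t$, and are alive at $t$. The \emph{blockers} of a non-initial rod born at $(w,t)$ are the rods present in $B(w,t)$.

Given an independent set $y$, accept the initial rods at the vertices of $y$. Then go through the other rods in order of birth, and accept each one that has no accepted blocker. Let $\varphi(y)$ be the set of sites of the accepted rods alive at time $\tau$. It has law $P_\tau(y,\cdot)$.

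Call a non-initial rod \emph{open} if it is accepted for at least one $y$. A \emph{chain from $v$} is a sequence $r_0,\dots,r_k$, with $k\ge0$, such that $r_0$ is the initial rod at $v$, each $r_i$ with $i\ge1$ is open and has $r_{i-1}$ as a blocker, and $r_k$ is alive at time $\tau$. Let $\Sup$ be the set of vertices from which there is a chain.

If a non-initial rod is accepted for exactly one of $y$ and $y'$, then so is one of its blockers. Tracing this back, $\varphi(y)\ne\varphi(y')$ implies that $y$ and $y'$ differ somewhere on $\Sup$. It remains to bound the expected number of chains from a fixed vertex $v_0$.

We express this expectation through an experiment. A walker starts at $v_0$ and carries a Poisson clock of rate $c$. When the clock rings, the walker steps from its position $v$ to each $u\in N[v]$ with probability $1/D$, and is killed with the remaining probability. Let $v_1,\dots,v_k$ be its steps up to time $\tau$, made at times $s_1<\dots<s_k$. Put $s_0=0$ and $s_{k+1}=\tau$. The walker lays down rods $r_0,\dots,r_k$, where $r_i$ is born at $(v_i,s_i)$ and has lifetime $s_{i+1}-s_i+e_i$, with independent $e_i\sim\mathrm{Exp}(1)$. The rod $r_0$ serves as the initial rod at $v_0$. The rods $r_1,\dots,r_k$ are added to an independent copy of $\Pi$. Then
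\begin{equation}\label{eq:mecke}
\E[\text{number of chains from }v_0]=e^{(c-1)\tau}\,\Prob[\text{the walker is not killed by time $\tau$, and $r_1,\dots,r_k$ are open}].
\end{equation}
To see this, apply the multivariate Mecke formula \cite{LastPenrose} to the left side. It gives a sum over the $v_i$ and an integral over the $s_i$, with density $\lambda^k$. The requirement that $r_i$ lives until $s_{i+1}$ for all $i$ contributes a factor $e^{-\tau}$, and leaves independent exponential excess lifetimes. The corresponding trajectory of the walker has density $e^{-c\tau}\lambda^k$.

\subsection{Running BP at one step of the walker}

Put $\kappa=(1-\rho)/100$. Choose an even $J\ge2$, then an integer $K$, and then $W$, so that
\begin{equation}\label{eq:constants}
2\rho^J\le\kappa,\qquad3^{J+1}/K\le\kappa,\qquad\big(3^{J+1}(1+W)+K\big)e^{-W}\le\kappa .
\end{equation}
These constants depend only on $\delta$. Put $T_0=\log D+JW$.

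We reveal the rods gradually as the walker moves. A \emph{query} $(w,t)$ reveals all rods of $\Pi$ and all initial rods in $B(w,t)$, with their lifetimes. The variable $e_{i-1}$ is revealed at the $i$-th step.

An \emph{item} is a rod of the walker, a revealed rod, or a query. The site of the query $(w,t)$ is $w$, and its \emph{end time} is $t$. The end time of a rod is the time at which it dies. An item already in existence at time $s$ is \emph{recent} if its end time is at least $s-JW$. The walker's current rod is always recent. The \emph{load} at time $s$ is the number of recent items.

Suppose that the walker steps to $u$ at a time $s\ge T_0$. Let $Q$ be the set of sites of the items that are recent just before the step. We \emph{test} the step by growing a tree of depth $J$ with root $(u,s)$. The nodes of depth less than $J$ are queried in breadth-first order. The children of a node are the rods of $\Pi$ that its query reveals for the first time, each recorded as its site and birth time. The test \emph{gives up} as soon as one of the following occurs.
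\begin{enumerate}
\item A newly revealed rod is an initial rod, or has lifetime greater than $W$.
\item $K$ queries have been made and another one is needed.
\item There is a \emph{collision}. This means that a non-root node has its site in $N[q]$ for some $q\in Q$, or that two nodes which are not parent and child have equal or adjacent sites.
\end{enumerate}
All queries in the test have times
\begin{equation}\label{eq:times}
t\ge s-(J-1)W\ge\log D+W.
\end{equation}
If the test does not give up, assign the value $1$ to the nodes of depth $J$. Working upwards, assign the value $1$ to a node exactly when none of its children has value $1$. The step is \emph{rejected} if the root receives the value $0$. Steps before time $T_0$ are not tested, and steps whose test gives up are not rejected.

\begin{lemma}\label{lem:sound}
The rod laid down at a rejected step is not open.
\end{lemma}

\begin{proof}
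Let $(w,t)$ be a queried node other than the root. We claim that its children are all of its blockers. Since the test did not give up, any other blocker is a rod of the walker, a rod revealed in an earlier test, or an earlier node of the present tree. In the first two cases it is alive at time $t\ge s-JW$, so it is recent, and its site $q\in Q$ satisfies $w\in N[q]$. This is a collision. In the third case it is not the parent of $(w,t)$, which is born after $t$, so again there is a collision.

It follows by induction from depth $J$ that a node of odd depth and value $1$ is accepted for every $y$, and a node of even depth and value $0$ is accepted for no $y$. The claim is needed only at odd depths, so the induction includes the root.
\end{proof}

\begin{lemma}\label{lem:step}
For every $M$, the following holds if $\theta$ is small enough in terms of $\delta$ and $M$. Condition on a history in which, at time $s\ge T_0$, the walker is at $v$ and the load is at most $M$. Let $p(u)$ be the conditional probability that a step to $u$ at time $s$ is not rejected. Then
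\[
\lambda\sum_{u\in N[v]}p(u)\Phi(u)\le\frac{1+\rho}2\,\Phi(v).
\]
\end{lemma}

\begin{proof}
Given the history, $\Pi$ is still a Poisson process outside the regions already queried. So we can generate the test as follows. For each query $(w,t)$, draw an independent Poisson process on $B(w,t)$ with the intensity of $\Pi$, allowing also negative birth times. Then discard the points that are born before time $0$ or lie in a region queried earlier.

If we never discard and never give up, we obtain the \emph{ideal tree}. This is a branching process of depth $J$ in which a node with site $w$ has, independently, a Poisson$(\lambda)$ number of children at each site of $N[w]$. The lifetimes have density $\ell e^{-\ell}$. The ideal tree has at most $3^{J+1}$ nodes in expectation, and its root receives the value $1$ with probability $F^J(\one)(u)$.

Suppose that the ideal tree has at most $K$ nodes, no lifetime above $W$, and no collision. Then nothing is discarded. Indeed, by \eqref{eq:times}, a child of $(w,t)$ is born after time $t-W\ge0$. If it lay in an earlier region $B(q,t')$, its site would be in $N[q]$ and we would have $t'\ge t-W\ge s-JW$. So either $q\in Q$, or $(q,t')$ is a node of the present tree that is neither its parent nor its child. Both cases are collisions.

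On this event, therefore, the test sees exactly the ideal tree, unless it reveals an initial rod. The lifetimes of the unrevealed initial rods are conditionally independent, and all that is known about them is upper bounds. By \eqref{eq:times}, each query reveals one with probability at most $De^{-t}\le e^{-W}$. Lemma~\ref{lem:BP} and \eqref{eq:constants} now give
\[
p(u)\le\omega^*(u)+3\kappa+\chi(u),
\]
where $\chi(u)$ is the probability of a collision in the ideal tree rooted at $u$.

We bound $\lambda\sum_{u\in N[v]}\chi(u)$ by first moments, using \eqref{eq:walks}. The expected number of nodes of depth $k$ with site $w$ is $\lambda^k\Adj^k(u,w)$. For $q\in Q$ and $1\le k\le J$, the nodes of depth $k$ with site in $N[q]$ therefore contribute
\[
\lambda^{k+1}\Adj^{k+2}(v,q)\le c^{k+1}\theta .
\]
Next consider two nodes whose lowest common ancestor has depth $i$ and site $w$, and which lie $j$ and $k$ levels below that ancestor. They are distinct and not parent and child exactly when $j+k\ge2$. The expected number of such pairs with equal or adjacent sites is at most
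\[
\sum_w\lambda^i\Adj^i(u,w)\,\lambda^{j+k}\Adj^{j+k+1}(w,w)\le c^{i+j+k}\theta .
\]
Altogether,
\[
\lambda\sum_{u\in N[v]}\chi(u)\le(M+1)(J+1)^3\,3^{3J+1}\,\theta,
\]
which is at most $\kappa$ for small $\theta$. By \eqref{eq:Phi}, and since $c<3$ and $1\le\Phi\le5$,
\[
\lambda\sum_{u\in N[v]}p(u)\Phi(u)\le\rho\,\Phi(v)+5(9\kappa+\kappa)\le\frac{1+\rho}2\,\Phi(v).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:support}}

Call the walker \emph{active} until it is killed or one of its steps is rejected, and stop the experiment at that moment. By \eqref{eq:mecke} and Lemma~\ref{lem:sound},
\begin{equation}\label{eq:goal}
\Prob[v_0\in\Sup]\le e^{(c-1)\tau}\,\Prob[\text{active at time }\tau].
\end{equation}
Put $g=(1-\rho)/2$.

We first show that the load is rarely high. Apart from the walker's current rod, every recent item can be charged to a step. We charge to the $i$-th step the rod $r_{i-1}$, and the queries and revealed rods of its test. Let $L_i$ be the total time after $s_i$ for which these items stay recent.

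The rod $r_{i-1}$ contributes at most $e_{i-1}+JW$ to $L_i$. There are at most $K$ queries, each contributing at most $JW$. Conditional on the past, the number of new rods revealed by a query is dominated by the sum of independent $\mathrm{Poisson}(3)$ and $\mathrm{Bin}(D,1/D)$ variables. In this domination, each rod contributes at most $JW$ plus an independent $\mathrm{Exp}(1)$ residual lifetime. So there is $\zeta>0$, depending only on $J,K,W$, such that $\E[e^{\zeta L_i}\mid\text{past}]\le2$.

Steps occur at rate at most $3$, so $\E\exp(\zeta\sum_{i:s_i\le\tau}L_i)\le e^{3\tau}$. The integral of the load over $[0,\tau]$ is at most $\tau+\sum_iL_i$. Choose $M$ with $\zeta(Mg/30-1)\ge6$. By Markov's inequality,
\begin{equation}\label{eq:load}
\Prob\big[\text{active at $\tau$, and the load exceeds $M$ for a total time greater than }g\tau/30\big]\le e^{-3\tau}.
\end{equation}
Now choose $\eta$ and $\Delta_0$ so that Lemma~\ref{lem:step} holds for this $M$.

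Call a time \emph{bad} if it is before $T_0$ or the load exceeds $M$. Let $\Theta_t$ be the total bad time in $[0,t]$, and let $V_t$ be the position of the walker. We claim that
\[
Z_t=\one\{\text{active at }t\}\;\Phi(V_t)\,\exp\big((c-1+g)t-15\,\Theta_t\big)
\]
is a supermartingale. At a time that is not bad, Lemma~\ref{lem:step} shows that its drift is at most
\[
\Big((c-1+g)-c+\frac{1+\rho}2\Big)Z_t=0 .
\]
At a bad time we use $\lambda\sum_{u\in N[v]}\Phi(u)\le15\,\Phi(v)$ instead, and the drift is at most $(g-1)Z_t\le0$. Hence $\E Z_\tau\le\Phi(v_0)\le5$, and so
\[
e^{(c-1)\tau}\,\Prob\big[\text{active at }\tau,\ \Theta_\tau\le T_0+g\tau/30\big]\le5e^{15T_0}e^{-g\tau/2}.
\]
Combining this with \eqref{eq:goal} and \eqref{eq:load},
\[
\Prob[v_0\in\Sup]\le5e^{15T_0}e^{-g\tau/2}+e^{-\tau}\le6e^{15JW}D^{15}e^{-g\tau/2}.
\]
This proves Theorem~\ref{thm:support} with $\gamma=g/2$.\qed

\section{Proofs of the Cutoff Theorems}\label{sec:proofs}

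\subsection{The hard-core model: Theorems~\ref{thm:main} and~\ref{thm:random}}

The upper bounds in Theorem~\ref{thm:main} follow from Theorem~\ref{thm:support} and Proposition~\ref{prop:discrete}, with $\nu=n(1+\lambda)$. The lower bound is proved in Appendix~\ref{app:lower}. When $\Delta=n^{o(1)}$, the window is $o(n\log n)$, and cutoff follows.

For Theorem~\ref{thm:random}, enlarge $\Delta_0$ so that $\eta\Delta_0^3\ge1$. Two distinct four-cycles through one vertex form a subgraph with at most seven vertices and more edges than vertices. For fixed $\Delta$, a random $\Delta$-regular graph or bipartite graph contains no such subgraph with probability $1-o(1)$ (see \cite{Wormald}). So Theorem~\ref{thm:main} applies.

\subsection{The Ising model: Theorem~\ref{thm:ising}}

Run the dynamics in continuous time, with each vertex updated at rate $1$. Thus $\nu=n$, and we may take $b=\Delta$. We show that the chain has $(e^{6\Delta/\delta^2},\delta)$-sparse supports. Proposition~\ref{prop:discrete} then gives the window. Cutoff follows from the theorem of Hayes and Sinclair \cite{HS} that, for fixed $\Delta$, the Glauber dynamics of a nearest-neighbor spin system with no frozen vertex has mixing time $\Omega(n\log n)$.

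Let $R(u,w)=\tanh|\beta_{uw}|$ for $uw\in E$, and $R(u,w)=0$ otherwise. The matrix $R$ is symmetric, with row sums at most $1-\delta$. Flipping the spin of $w$ changes the conditional probability of $\sigma_u=+1$ by at most $R(u,w)$.

\paragraph{The random map.}
Give each update of $u$ an independent label, which equals $w$ with probability $R(u,w)$ and is empty with the remaining probability. We run the chain from all initial states together. At each time a vertex is either \emph{unknown}, or \emph{known} and has the same spin in all copies. Initially every vertex is unknown.

At an update of $u$, let $U$ be its set of unknown neighbors and let $q=\sum_{w\in U}R(u,w)$. Let $p(\sigma)$ be the conditional probability of $+1$ at $u$. Let $p_0$ be the smaller of $1-q$ and the minimum of $p(\sigma)$ over all $\sigma$ that agree with the known spins. Then $p_0\le p(\sigma)\le p_0+q$ for all such $\sigma$. The update has two cases.
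\begin{itemize}
\item If the label lies in $U$, then $u$ becomes unknown. Using one shared uniform variable, the copy in state $\sigma$ sets $u$ to $+1$ with probability $(p(\sigma)-p_0)/q$.
\item Otherwise $u$ becomes known, and all copies set it to $+1$ with probability $p_0/(1-q)$.
\end{itemize}
Each copy follows the Glauber dynamics. Let $\varphi$ be the resulting map at time $\tau$.

From a point $(u,t)$, walk backwards in time. At each update of the current vertex, jump to its label, or die if the label is empty. The point $(u,t)$ is unknown exactly when this walk reaches time $0$, and we call the vertex it reaches the \emph{root} of $(u,t)$. The probability that $(u,t)$ has root $v$ is $e^{t(R-I)}(u,v)$. This matrix has row and column sums at most $e^{-\delta t}$. Two backward walks are independent until they meet, and then they coalesce.

A \emph{link from $v$ to $v'$} is an update of some vertex $u$ such that, just before the update, its label has root $v'$ and some neighbor of $u$ has root $v\ne v'$. Let $\Sup$ be the set of $v$ for which there are links $v=v_0\to v_1\to\dots\to v_k$ at increasing times before $\tau$, with $k\ge0$, such that $v_k$ is the root of a point at time $\tau$. By induction over the updates, $\varphi(y)$ depends only on the restriction of $y$ to $\Sup$. After erasing loops, we may assume that $v_0,\dots,v_k$ are distinct.

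\paragraph{Two walks.}
For all $w$ and $t$,
\begin{equation}\label{eq:two}
\sum_z\Prob[(w,t)\text{ and }(z,t)\text{ have the same root}]
\le e^{-\delta t}+2\int_0^te^{-2\delta(t-t')}e^{-\delta t'}\,dt'\le\frac3\delta\,e^{-\delta t}.
\end{equation}
The first term accounts for $z=w$. For $z\ne w$, the walks must coalesce at some time $t'$. The walk from $w$ survives back to $t'$ with probability at most $e^{-\delta(t-t')}$. The walk from $z$, summed over $z$, is at any given vertex at time $t'$ with total weight at most $e^{-\delta(t-t')}$. The rates at which one walk jumps onto the other sum to at most $2$. The merged walk then survives with probability at most $e^{-\delta t'}$.

\paragraph{Counting sequences of links.}
Let the $i$-th link be an update of $u_i$ at time $t_i$, with label $w_i$, and let $z_i$ be the neighbor of $u_i$ with root $v_{i-1}$. Put $t_{k+1}=\tau$, and let $(z_{k+1},\tau)$ be a point with root $v_k$. By the Mecke formula, we may add these $k$ updates to an independent copy of the update process, with density $\prod_iR(u_i,w_i)$.

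Divide the backward walks into groups. Group $0$ is the walk from $(z_1,t_1)$. For $i\ge1$, group $i$ consists of the walks from $(w_i,t_i)$ and $(z_{i+1},t_{i+1})$. The roots are distinct, so walks from different groups never meet, and only group $i$ can use the $i$-th added update. The probability of the whole event is therefore at most the product of the probabilities for the separate groups.

Group $0$, summed over $z_1$, contributes at most $e^{-\delta t_1}$. Given $z_i$, the choice of $u_i$ and $w_i$ contributes at most $\Delta$. For group $i\ge1$, consider the points at time $t_i$ that have the same root as $(w_i,t_i)$. The added update at most doubles their number. Each of them is the ancestor of at most $e^{-\delta(t_{i+1}-t_i)}$ points at time $t_{i+1}$, in expectation. By \eqref{eq:two}, group $i$, summed over $z_{i+1}$, contributes at most $(6/\delta)e^{-\delta t_{i+1}}$. Hence
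\[
\Prob[v\in\Sup]\le e^{-\delta\tau}\sum_{k\ge0}\Big(\frac{6\Delta}\delta\Big)^k\int_{0<t_1<\dots<t_k}\prod_{i=1}^ke^{-\delta t_i}\,dt_i=e^{6\Delta/\delta^2}e^{-\delta\tau}.
\]
This completes the proof of Theorem~\ref{thm:ising}.\qed

\section{Conclusions}

Theorem~\ref{thm:criterion} reduces cutoff to a first-moment estimate for a coupling. For the hard-core model, BP supplies that estimate up to the uniqueness threshold.

We have not proved cutoff on all graphs for $\lambda<\lambda_c(\Delta)$. Theorem~\ref{thm:main} needs large degree and few four-cycles, because these make BP accurate along a chain. Spectral independence avoids both assumptions, but it does not control the dynamics locally far from equilibrium, which is what our argument uses. For the Ising model, the range between $\Delta\tanh|\beta|=1$ and $(\Delta-1)\tanh|\beta|=1$ is likewise not covered.

Our method also does not locate the cutoff. For fixed $\Delta$ we expect the true window to be $O(n)$. The extra factor $\log\log n$ comes only from the maximum of $|\Clu(v)|$ in Lemma~\ref{lem:window}.

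\appendix

\section{Continuous versus Discrete Time: Proof of Proposition~\ref{prop:discrete}}\label{app:discrete}

The use of a maximal function below follows \cite{BHP}. Let $\bar d(k)$ be the worst-case distance of the discrete chain from $\mu$ after $k$ steps. By time $t$ the continuous chain has made a $\mathrm{Poisson}(\nu t)$ number of steps, so
\begin{equation}\label{eq:poisson}
d(t)\le\bar d(k)+\Prob[\mathrm{Poisson}(\nu t)<k].
\end{equation}
By \eqref{eq:mix}, the spectral gap of the continuous chain is at least $\gamma$. So on functions of mean zero, the eigenvalues of $P$ lie in $[0,1-\alpha]$, where $\alpha=\gamma/\nu$.

We may assume $\Tmix(\eps)\ge2$. Put
\[
k=\Tmix(\eps)-1,\qquad m=\lceil\alpha^{-1}\log(32/\eps^3)\rceil,\qquad t=(k-m-2\sqrt k)/\nu,\qquad s=s(\eps/4).
\]
If $t<s$, then $k=O(m+\nu s)$ and both claims hold. So assume $t\ge s$.

Choose $x$ and $B$ such that $f=\one_B-\mu(B)$ satisfies $P^kf(x)>\eps$. Define
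\[
f^*=\sum_{i\ge m}|P^i(I-P)f| .
\]
Then $|P^jf|\le f^*$ for all $j\ge m$. For $i\ge1/\alpha$, the function $z^i(1-z)$ is increasing on $[0,1-\alpha]$. Hence
\[
\|f^*\|_{L^2(\mu)}\le\sum_{i\ge m}\alpha(1-\alpha)^i\le e^{-\alpha m}.
\]
It follows that $B^*=\{f^*>\eps/2\}$ has $\mu(B^*)\le\eps/8$. On the other hand, for each $j\le k-m$,
\[
\eps<P^j(P^{k-j}f)(x)\le\eps/2+P^j(x,B^*).
\]
By Chebyshev's inequality, $\mathrm{Poisson}(\nu t)\le k-m$ with probability at least $3/4$. So $P_t(x,B^*)>3\eps/8$, and $d(t)>\eps/4$.

Now \eqref{eq:mix} gives $t\le\gamma^{-1}\log(4nA/\eps)$. Therefore $k=O(n\log(nA/\eps))$, which is the first claim.

Theorem~\ref{thm:criterion} gives $d(t-s)>1-\eps/4$. Put $k'=\lfloor\nu(t-s)-\sqrt{2k\log(2/\eps)}\rfloor$. Since $\nu(t-s)\le k$, we have $\Prob[\mathrm{Poisson}(\nu(t-s))<k']\le\eps/2$. If $k'\ge0$, then \eqref{eq:poisson} gives $\bar d(k')>1-\eps$. So in all cases $\Tmix(1-\eps)>k'$, and
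\[
\Tmix(\eps)-\Tmix(1-\eps)\le m+\nu s+O\big(\sqrt{k\log(2/\eps)}\big).
\]
By the first claim, the last term is $O(n\log(2A/\eps))$. This proves the second claim.\qed

\section{The Lower Bound in Theorem~\ref{thm:main}}\label{app:lower}

Let $\Delta\le n^{1/4}$ and $t=\frac1{16}\log n$. We show that $d(t)\to1$ as $n\to\infty$, uniformly over the instances in the theorem. The bound $\Tmix(1/4)\ge\frac1{20}n\log n$ then follows from \eqref{eq:poisson}. Write $p_v$ for the probability under $\mu$ that $v$ is occupied. Since $p_v=\lambda\,\mu(N[v]\text{ is empty})$, we have $e^{-3}\lambda\le p_v\le\lambda\le1/2$.

First suppose that $\lambda\le n^{-1/8}$. Start from an independent set $I$ with $|I|\ge n/D\ge n^{3/4}/2$. Each initial particle survives until time $t$ with probability $n^{-1/16}$, independently of the others. So with probability $1-o(1)$, at least $\frac12n^{-1/16}|I|$ vertices of $I$ are occupied at time $t$. Under $\mu$ this event has probability at most $2n^{-1/16}$, by Markov's inequality.

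Now suppose that $\lambda>n^{-1/8}$. Let $f_v(x)=\one\{v\in x\}-p_v$. This function has variance $p_v(1-p_v)$ and Dirichlet form $p_v$. By the spectral theorem and Jensen's inequality,
\[
\langle f_v,P_tf_v\rangle_\mu\ge p_v(1-p_v)\,e^{-t/(1-p_v)}\ge\tfrac12p_ve^{-2t}.
\]
For a state $x$, put $\psi_x=\sum_vf_v(x)f_v$. Summing the last display over $v$ gives $\E_{x\sim\mu}[P_t\psi_x(x)]=\Omega(n^{3/4})$. Fix $x$ with $P_t\psi_x(x)=\Omega(n^{3/4})$, and write $\psi=\psi_x$.

The function $\psi$ has mean zero under $\mu$, and changes by at most $1$ in each jump of the chain. The total jump rate is at most $n$ and the spectral gap is at least $\gamma$, so $\Var_\mu(\psi)\le n/\gamma$.

By \eqref{eq:mecke}, the expected number of chains from any vertex up to time $\tau$ is at most $e^{2\tau}$. So $P_\tau\psi$ changes by at most $e^{2\tau}$ in each jump. The quadratic variation of the martingale $P_{t-u}\psi(X_u)$, with $X_0=x$, then gives
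\[
\Var\big(\psi(X_t)\big)\le nt\,e^{4t}=O(n^{5/4}\log n).
\]
Both variances are $o(n^{3/2})$, while the means differ by $\Omega(n^{3/4})$. Chebyshev's inequality gives $d(t)\to1$.\qed

\end{document}
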